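# Soergel bimodules and a duality for affine Deligne–Lusztig varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Class polynomials control the emptiness pattern and the dimension of affine Deligne–Lusztig varieties, but do not determine the boundary maps that govern their homology. For a split group over $\mathbb F_q((\varpi))$, and for all $\tilde w$ and $b$, we compute the Iwahori-fixed part of the homology of $X_{\tilde w}(b)$, in each degree and weight, as a twisted Hochschild homology of Soergel bimodules. A second interpretation of the same complex gives a duality between $X_{\tilde w}(b)$ and $X_{\tilde w^{-1}}(b^{-1})$. It mixes degrees with weights and twists the Hecke action by the Iwahori–Matsumoto involution.

## Introduction

**0.1.** Let $G$ be a split connected reductive group over $\mathbb F_q$. Let $\breve F=\bar{\mathbb F}_q((\varpi))$, with Frobenius $\mathrm{Fr}$. Let $I\subset G(\breve F)$ be the standard Iwahori subgroup and $\tilde W=W\rtimes\Omega$ the extended affine Weyl group. The affine Deligne–Lusztig variety
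$$X_{\tilde w}(b)=\{gI;\ g^{-1}b\,\mathrm{Fr}(g)\in I\tilde wI\}$$
carries an action of the twisted centralizer $J_b$ of $b$.

He [He] expressed its dimension through the class polynomials of the affine Hecke algebra. He and Nie [HN2] compared these polynomials with those of parabolic subalgebras, and so recovered the emptiness theorems of [GHKR] and [GHN]. Both arguments rest on Deligne–Lusztig reduction. In homology, this reduction gives long exact sequences whose boundary maps the cocenter does not record. Here we lift the cocenter to Soergel bimodules and obtain the homology groups themselves.

Let $\Lambda=\bar{\mathbb Q}_l$, with $l\nmid q$. Put $H_i(X)=\varinjlim H^{-i}(Z,\omega_Z)$, where $Z$ runs over the closed subsets of finite type. Let $H_{i,j}(X)$ be its graded piece of weight $-j$. It vanishes unless $0\le j\le i$. For $X$ of finite type it is dual to $\mathrm{gr}^W_jH^i_c(X)$.

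Every twisted conjugacy class has a representative $b\in G(\mathbb F_q((\varpi)))$ lifting a straight element $\tilde v$, which we choose as in §1.1. Then $I_b=I\cap J_b$ is an Iwahori subgroup of $J_b$, and
$$M_{i,j}(\tilde w,b)=H_{i,j}(X_{\tilde w}(b))^{I_b}$$
is a module over its Hecke algebra $\mathcal H_b$. For $GL_n$, these modules determine the representations $H_{i,j}(X_{\tilde w}(b))$ completely (§1.3).

**0.2.** Write $\tilde v=v\tau$ and $\tilde w=w\tau$, with $v,w\in W$ and $\tau\in\Omega$. If the components in $\Omega$ differ, the variety is empty. Let $X^\circ_{\tilde w}(b)$ be the part in the neutral component of the affine flag variety. Its translates under $J_b$ cover $X_{\tilde w}(b)$.

To two complexes $A,C$ of Soergel bimodules, Section 2 attaches a bigraded twisted Hochschild homology $\mathbf H_{n,m}(A,C)$. Its definition is purely algebraic. Let $F_x$ be the Rouquier complex of $x\in W$.

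**Theorem A.** *For all $\tilde w$, $b$, $i$ and $j$,*
$$H_{i,j}(X^\circ_{\tilde w}(b))^{I_b}\cong \mathbf H_{i-j,\,-j-2\ell(v)}(F_v,F_{w^{-1}}).$$

**0.3.** The algebra $\mathcal H_b$ is generated by elements $T_s$ with $(T_s-q_s)(T_s+1)=0$, and by elements $T_\omega$ indexed by the group $\Omega_b$ of length zero elements. It is also the Hecke algebra of $J_{b^{-1}}$. Our main result is the following.

**Theorem B.** *There is a character $\chi$ of $\Omega_b$, independent of $\tilde w$, with the following property. Put $d=\ell(\tilde w)-\ell(\tilde v)$. For all $i,j$ there is a linear isomorphism*
$$D:M_{i,j}(\tilde w,b)\xrightarrow{\ \sim\ }M_{i+d-j,\ 2d-j}(\tilde w^{-1},b^{-1})$$
*such that $DT_s=-q_sT_s^{-1}D$ and $DT_\omega=\chi(\omega)T_\omega D$.*

For example, let $b=1$ and let $\tilde w$ be a simple reflection. Then $D$ exchanges $H_{2,2}$, induced from a trivial representation, with $H_{1,0}$, induced from a Steinberg representation. In general $d$ is not the dimension of the variety, and no smoothness or equidimensionality is assumed.

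Class polynomials are polynomials in $q^{1/2}-q^{-1/2}$, hence invariant under $q^{1/2}\mapsto-q^{-1/2}$. Theorem B is a homological counterpart of this symmetry.

**0.4.** As consequences, we get a homological form of the "dimension = degree" theorem, and we locate the top-dimensional components in the lowest homology group of the dual variety.

**Theorem C.** *The variety $X_{\tilde w}(b)$ is nonempty if and only if $\mathbf H(F_v,F_{w^{-1}})\ne0$. Suppose that it is nonempty, of dimension $r$.*

1. *The least $m$ with $\mathbf H_{*,m}(F_v,F_{w^{-1}})\neq0$ is $-2r-2\ell(v)$.*
2. *$M_{i,j}(\tilde w^{-1},b^{-1})=0$ if $i<d$ or $j<2(d-r)$. For $j=2(d-r)$ it is nonzero only when $i=d$, and $D$ then identifies it with the space of $I_b$-invariant $r$-dimensional cycles on $X_{\tilde w}(b)$.*
3. *If $G=GL_n$ and $b$ is superbasic, then*
$$\dim\mathrm{gr}^W_jH^i_c(X^\circ_{\tilde w}(b))=\dim\mathrm{gr}^W_{2d-j}H^{i+d-j}_c(X^\circ_{\tilde w^{-1}}(b^{-1})).$$

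**0.5.** The main external input is the work of Bezrukavnikov and Yun [BY], who realize Soergel bimodules both by equivariant sheaves and by monodromic sheaves. Frobenius scales the polynomial ring by $q$ in one realization and by $q^{-1}$ in the other. A single algebraic complex therefore computes the homology of two varieties, with different gradings.

Several other ideas come from earlier work.

- Zhu [Z] identifies Frobenius traces of affine Hecke categories with sheaves on the stack of isocrystals; see [GRV] for finite groups. Proposition 3.4 is an elementary formula of this kind, which we prove directly.
- For finite groups, Eteve [E] related tilting sheaves to Alvis–Curtis duality on characters, and suggested a deeper link with Koszul duality.
- The weight argument of §4.2 follows [WW]. Untwisted derived traces of Soergel categories are studied in [GHW].
- The regrading in Theorem B has the shape of the curious Poincaré duality of [HRV]. Galashin and Lam [GL] derived such a symmetry for open Richardson varieties from Koszul duality.

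We do not treat mixed characteristic or unipotent representations without Iwahori-fixed vectors, and we do not compute $\chi$.

## 1. Straight elements and twisted centralizers

**1.1.** We use the geometric description of straight elements from [HN1]. Let $V$ be the reduced apartment and $C_0$ the base alcove. An element $\tilde v$ is *straight* if $\ell(\tilde v^n)=n\ell(\tilde v)$ for all $n>0$. Each twisted conjugacy class contains a lift of such an element [He, Theorem 3.7].

Let $\nu\in V$ be the Newton point of $\tilde v$, so that $t^{-\nu}\tilde v$ acts on $V$ with finite order. Its fixed space is $V_{\tilde v}=\{p;\ \tilde vp=p+\nu\}$. Call a wall *parallel* if it is stable under translation by $\mathbb R\nu$. Let $C_\nu\supset C_0$ be the chamber cut out by the parallel walls.

If a wall separates $C_0$ from $\tilde vC_0$, then by straightness its images under the powers of $\tilde v$ are distinct. Such a wall is not parallel. Hence $\tilde vC_\nu=C_\nu$, and averaging over $t^{-\nu}\tilde v$ shows that $E=V_{\tilde v}\cap C_\nu$ is nonempty.

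Call $p\in E$ *generic* if it lies on no wall. Generic points are dense in $E$. For such a point, write its alcove as $z_pC_0$ with $z_p\in W$, and put $z_p^{-1}\tilde vz_p=v_p\tau$. This element is straight, because its $n$-th power has length equal to the number of walls crossing $[p,p+n\nu]$.

After replacing $\tilde v$ by such a conjugate, we assume that $C_0$ contains a generic point $p^0$.

Put $\delta=\mathrm{Ad}(\tau)$. Write $p\to p'$ if
$$z_{p'}=z_px,\qquad v_p=xy,\qquad \ell(v_p)=\ell(x)+\ell(y).$$
Then $v_{p'}=y\delta(x)$, and this product is also reduced.

**Lemma 1.1.** *Any two generic points are joined by a chain of arrows and reversed arrows.*

*Proof.* Suppose that $p'-p$ lies in a small fixed neighborhood of $\nu/2$. For every root $\alpha$ with $\langle\alpha,\nu\rangle\ne0$, both $\langle\alpha,p'-p\rangle$ and $\langle\alpha,p+\nu-p'\rangle$ have the sign of $\langle\alpha,\nu\rangle$. No parallel wall meets $E$. So the broken line $p,p',p+\nu$ crosses no wall twice, and $p\to p'$.

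Two nearby generic points thus have arrows to a common point. Since $E$ is convex, the lemma follows. ∎

**1.2.** The group $J_b$ is an inner form of the centralizer $M$ of $\nu$. The element $b$ normalizes the Iwahori subgroup $I\cap M(\breve F)$, whose alcove is $C_\nu$. Bruhat–Tits theory gives the following description of $\mathcal H_b$.

- The Iwahori–Weyl group of $J_b$ is the centralizer $W_b$ of $\tilde v$ in $\tilde W$.
- Its length zero subgroup $\Omega_b\cong\pi_1(M)$ is the stabilizer of $C_\nu$.
- Its simple reflections correspond to those $\tilde v$-orbits $O$ of walls of $C_\nu$ that generate a finite reflection group.

The generator attached to $O$ is $T_O=(q_O+1)e_O-1$. Here $e_O$ projects onto the invariants of the corresponding parahoric subgroup, and $\log_qq_O$ is the number of reflections in that finite group. These data are the same for $b^{-1}$.

By averaging again, choose $p_O\in V_{\tilde v}$ in the relative interior of the face of $C_\nu$ defined by $O$. Move it along $\nu$ so that it lies only on parallel walls. For a generic $p$ close to $p_O$, the walls in $O$ correspond under $z_p$ to a set $K$ of simple reflections of $W$. Then

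$(*)$ $W_K$ is finite, $v_p\tau$ permutes $K$ transitively, and $v_p$ is minimal in $W_Kv_p$.

**1.3.** We pass to Kac–Moody groups. For each irreducible component of $W$, take the cocharacter lattice freely generated by the simple coroots and by one element on which all simple roots of that component equal $1$. Let $\mathcal G$ be the resulting split Kac–Moody group over $\mathbb F_q$, with Borel subgroup $B=TU$. Then $\mathrm{Fl}=\mathcal G/B$ is the neutral component of the affine flag variety [PR, §9].

Lift $\delta$ to a pinned automorphism of $\mathcal G$, and write $\dot x$ for the Tits lift of $x\in W$. From now on we replace varieties by their perfections over $\bar{\mathbb F}_q$, so that $\mathrm{Fr}$ is invertible.

Put $\sigma_\pm=\delta\,\mathrm{Fr}^{\pm1}$. For $\sigma=\sigma_\pm$, let $\theta=\dot v\sigma$. It acts on $\mathrm{Fl}$, and on $\mathcal G$ as $\mathrm{Ad}(\dot v)\circ\sigma$. Put $J=\mathcal G^\theta$ and
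$$X^\pm=\{y\in\mathrm{Fl};\ (y,\theta y)\text{ has relative position }w\}.$$
The condition $g^{-1}b\,\mathrm{Fr}^{-1}(g)\in I\tilde wI$ is equivalent to $g^{-1}b^{-1}\mathrm{Fr}(g)\in I\tilde w^{-1}I$. Lang's theorem for tori removes the dependence on lifts and pinnings. Therefore
$$X^+\cong X^\circ_{\tilde w}(b),\qquad X^-\cong X^\circ_{\tilde w^{-1}}(b^{-1}).$$

By Deligne–Lusztig reduction and [He, Theorem 4.8], each $H_i(X^\pm)$ has a finite filtration whose graded pieces are subquotients of compact inductions of unipotent representations of parahoric subgroups. On the pro-$p$ Iwahori invariants of such a representation, the finite torus acts trivially. So the invariants under $U\cap J$, $B\cap J$ and $I_{b^{\pm1}}$ coincide. We denote them by $M^\pm=\bigoplus M^\pm_{i,j}$.

For $GL_n$, all these unipotent representations are in the principal series. The whole homology then lies in the Iwahori block.

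Let $\mathcal H_b^\circ\subset\mathcal H_b$ be the subalgebra attached to $W_b\cap W$. Since $\pi_1(M)\to\pi_1(G)$ is onto,
$$M_{i,j}(\tilde w^{\pm1},b^{\pm1})=\mathcal H_b\otimes_{\mathcal H^\circ_b}M^\pm_{i,j}.\tag{1.1}$$

**Lemma 1.2.** *Let $v=v_p$ and $\sigma=\sigma_\pm$. For $H=B$ or $U$, the group $H$ acts transitively on $H\dot vH$ by $\sigma$-conjugation. If $K$ satisfies $(*)$, the standard parabolic subgroup $\mathbf P$ of type $K$ acts transitively on $\mathbf P\dot vB$.*

*Proof.* The Iwahori double coset of a straight element is a single twisted conjugacy class under $I$ [He, Proposition 4.5]; see also [GHKR, Theorem 2.1.2]. If a conjugating element carries $\dot v$ into $U\dot vU$, its torus part is $\theta$-fixed and may be dropped. This proves the claim for $U$ and $\sigma_+$.

The map $h\mapsto\sigma^{-1}(h)^{-1}$ turns $\sigma$-conjugation into $\sigma^{-1}$-conjugation. This gives the claim for $\sigma_-$.

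The Levi subgroups $T\subset B$ and $L\subset\mathbf P$ are $\theta$-stable. Lang's theorem for these groups reduces the remaining claims to the case of $U$. ∎

## 2. Twisted Hochschild homology

**2.1.** Let $R=\mathrm{Sym}(X^*(T)\otimes\Lambda)$, with linear forms in degree $2$. Let $B_s=R\otimes_{R^s}R$, with $1\otimes1$ in degree $-2$. There are bimodule maps
$$\eta:R\to B_s,\quad 1\mapsto\alpha_s\otimes1+1\otimes\alpha_s,\qquad\qquad\varepsilon:B_s\to R,\quad f\otimes g\mapsto fg,$$
of degrees $0$ and $2$. Let $\mathcal S$ be the category of finite sums of shifts of tensor products of the $B_s$, with graded Hom spaces. We omit the sign $\otimes_R$.

Let $F_s$ be the complex $R\xrightarrow{\eta}B_s$, in homological degrees $1$ and $0$. Let $F_x$ be the product of the $F_s$ along a reduced word for $x$. By [R], different words give homotopy equivalent complexes, and right multiplication by $f\in R$ on $F_x$ is homotopic to left multiplication by $x(f)$.

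Let $\varphi$ be the automorphism of $R$ given by $q^{-1}\delta$ on linear forms. It acts on $\mathcal S$ by transport of structure, and $\varphi(F_x)\cong F_{\delta(x)}$.

**2.2.** Let $N$ be a bimodule over a dg category $\mathcal C$. Its Hochschild homology $HH(\mathcal C;N)=\int^PN(P,P)$ is computed by the bar complex with terms
$$\bigoplus N(P_n,P_0)\otimes\mathrm{Hom}(P_0,P_1)\otimes\cdots\otimes\mathrm{Hom}(P_{n-1},P_n).$$
It is unchanged on passing to a generating subcategory, and it commutes with increasing unions of subcategories.

For bounded complexes $A,C$ over $\mathcal S$, define
$$\mathbf H(A,C)=HH_*\bigl(\mathcal S;\ (P,P')\mapsto\mathrm{Hom}(P,A\,\varphi(P')\,C)\bigr).$$
In $\mathbf H_{n,m}$, the index $n$ is the total homological degree and $m$ is the internal degree.

**2.3.** Consider the double bar complex
$$\int^{P,Q}\mathrm{Hom}(P,A_1Q)\otimes\mathrm{Hom}(Q,A_2\varphi(P)C).$$
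By Yoneda's lemma, contracting $Q$ or $P$ is a quasi-isomorphism. This gives the *cyclicity isomorphism*
$$\mathbf H(A_1A_2,C)\cong\mathbf H(A_2\varphi(A_1),C).$$
For each arrow $p\to p'$, fix homotopy equivalences $F_{v_p}\simeq F_xF_y$ and $F_y\varphi(F_x)\simeq F_{v_{p'}}$ of degree zero. We obtain a bigraded isomorphism
$$c_{p,p'}:\mathbf H(F_{v_p},C)\xrightarrow{\sim}\mathbf H(F_{v_{p'}},C).$$

## 3. A Lefschetz formula

**3.1.** We treat two cases together: $(H,\sigma)=(B,\sigma_+)$ and $(H,\sigma)=(U,\sigma_-)$. Put $\mathcal X=\mathcal G/H$. All complexes on $\mathcal X$ are $H$-equivariant and have finite-dimensional support. We use the usual dg enhancements.

For $H=B$, let $\mathcal C$ be the category of all such constructible complexes. For $H=U$, let $\mathcal C$ be the subcategory of *monodromic* complexes, generated by pullbacks from $\mathrm{Fl}$. In that case we also allow ind-objects as coefficients.

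For a complex $C$, let $\tilde C$ be the $\mathcal G$-equivariant complex on $\mathcal X\times\mathcal X$ whose $!$-restriction to $\{1\}\times\mathcal X$ is $C$. Convolution is
$$P*C=\mathrm{pr}_{2*}(\mathrm{pr}_1^!P\otimes^!\tilde C).$$
Let $\nabla_x$ be the $*$-extension of the dualizing complex of $H\dot xH/H$. Then $\nabla_x*\nabla_y=\nabla_{xy}$ when lengths add.

Let $\mathbb 1$ be the unit for convolution on $\mathcal C$. For $H=B$ it is the skyscraper sheaf. For $H=U$ it is the cofree unipotent local system on $T=B/U$, with its evaluation map to the skyscraper sheaf. In the latter case $R\Gamma(T,\mathbb 1)=\Lambda$, and $\mathbb 1$ is isomorphic to its pullback under any isogeny.

For any $A$, and for $C$ in $\mathcal C$ or its ind-completion, put
$$\mathsf T(A,C)=HH\bigl(\mathcal C;\ (P,P')\mapsto R\mathrm{Hom}(P,A*\sigma_*P'*C)\bigr).$$
Note that $\mathsf T(\mathbb 1*A,C)=\mathsf T(A,C)$. Cyclicity is defined as in §2.3.

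**3.2.** Let $Y,Y'\subset\mathcal X$ be finite closed unions of Bruhat cells. An $H\times H$-equivariant complex $\mathcal K$ on $Y\times Y'$ defines a bimodule
$$N_{\mathcal K}(P,Q)=R\Gamma_{H\times H}\bigl(\mathcal K\otimes^!(\mathbb DP\boxtimes Q)\bigr).$$
In the next lemma, $P$ and $Q$ run over the objects of $\mathcal C$ supported on $Y$ and $Y'$.

**Lemma 3.1.** *Let $\mathcal K_1$ and $\mathcal K_2$ be such complexes on $Y\times Y'$ and $Y'\times Y$. If $H=U$, assume that $\mathcal K_2$ is ind-monodromic in both variables. Then, naturally,*
$$\int^{P,Q}N_{\mathcal K_1}(P,Q)\otimes N_{\mathcal K_2}(Q,P)=R\Gamma_{H\times H}(\mathcal K_1\otimes^!\mathcal K_2^t),$$
*where $t$ denotes transposition. If $Y=Y'$, then $\int^PN_{\mathcal K_2}(P,P)=R\Gamma_H(\Delta^!\mathcal K_2)$.*

*Proof.* External products of objects of $\mathcal C$ generate the category of possible $\mathcal K_2$. Indeed, on each product of cells the cohomology sheaves are built from constant sheaves. By the Künneth formula, this category is the tensor product of the two factors, ind-completed when $H=U$.

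It therefore suffices to compare both sides naturally for $\mathcal K_2=Q_0\boxtimes\mathbb DP_0$. In that case
$$N_{\mathcal K_2}(Q,P)=R\mathrm{Hom}(Q,Q_0)\otimes R\mathrm{Hom}(P_0,P).$$
By Yoneda's lemma, the left sides are $N_{\mathcal K_1}(P_0,Q_0)$ and $R\mathrm{Hom}(P_0,Q_0)$. These equal the right sides. ∎

Suppose that $A$ is a $*$-extension from $\Sigma/H$, where $\Sigma\subset\mathcal G$ is locally closed and $H$-bi-invariant. Let $\bar\Sigma$ be the quotient of $\Sigma$ on the right by a sufficiently small congruence subgroup. Pull $A$ back to $\bar\Sigma$ by $*$. Further pullbacks, indicated by variables, are $!$-pullbacks.

By base change and the projection formula, the bimodule defining $\mathsf T(A,C)$ restricts on $Y$ to $N_{\mathcal K}$. Here $\mathcal K$ is the direct image of $A(h)\otimes^!\tilde C(h\sigma y',y)$ under $\bar\Sigma\times Y\times Y\to Y\times Y$, and the action is
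$$(k,k')\cdot(h,y,y')=(kh\sigma(k')^{-1},ky,k'y').$$
For $H=U$, this kernel is ind-monodromic because $C$ is. Lemma 3.1 gives
$$\mathsf T(A,C)=\varinjlim_Y R\Gamma_H\bigl(\bar\Sigma\times Y,\ A(h)\otimes^!\tilde C(h\sigma y,y)\bigr),\tag{3.1}$$
where $H$ acts on $\bar\Sigma$ by $\sigma$-conjugation. Shrinking the congruence subgroup pulls the sheaf back along an affine bundle, and so changes nothing.

**Lemma 3.2.** *Let a pro-algebraic group $\Gamma$ act transitively on $\Sigma=\varprojlim\Sigma_a$. Assume that the $\Sigma_a$ are smooth varieties and that the transition maps are equivariant with irreducible fibers. Let $Q$ and $S_a$ be the stabilizers of a base point in $\Sigma$ and $\Sigma_a$, and assume that $S_a^\circ$ is pro-unipotent. If $Z\to\Sigma_a$ is equivariant with fiber $Z_0$, then*
$$R\Gamma_\Gamma(Z,\mathcal F)=R\Gamma(Z_0,\mathcal F)^Q$$
*for every equivariant complex $\mathcal F$.*

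*Proof.* The left side is $R\Gamma_{S_a}(Z_0,\mathcal F)=R\Gamma(Z_0,\mathcal F)^{\pi_0(S_a)}$. It remains to show that $Q\to\pi_0(S_a)$ is onto.

For $a'>a$, the quotient $S_a/S_{a'}$ is irreducible. So each component of $S_a$ meets every $S_{a'}$. These intersections form a decreasing sequence of finite unions of cosets. Their images in each algebraic quotient of $\Gamma$ are closed, and hence stabilize. The intersections therefore have a common point, which lies in $Q$. ∎

**3.3.** Fix $v=v_p$, with $\theta$ and $J$ as in §1.3. Let $\lambda(y)=(\theta y,y)$, and define the complex of $J$-representations
$$\Psi_v(C)=\varinjlim_YR\Gamma(Y,\lambda^!\tilde C).$$

**Lemma 3.3.** *We have $H^{-i}\Psi_v(\mathbb 1*\nabla_{w^{-1}})=H_i(X^\pm)$, compatibly with $J$ and $\mathrm{Fr}$.*

*Proof.* For $H=B$ this is base change.

For $H=U$, the complex $\lambda^!\tilde C$ is a $*$-extension from the $T$-torsor over $X^-$. Étale locally on $X^-$, it is the external product of $\omega_{X^-}$ with the pullback of $\mathbb 1$ under a Lang isogeny of $T$. The cohomology of this pullback is canonically $\Lambda$. So its direct image to $X^-$ is $\omega_{X^-}$. ∎

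Suppose that $K$ is empty or satisfies $(*)$. Let $\mathbf P$ be the corresponding parabolic subgroup and $L$ its Levi subgroup. For $A$ supported on $\mathbf P/H=L/(H\cap L)$, put
$$\Phi(A)=R\Gamma\bigl(L/(H\cap L),\mathrm{Lang}^*A\bigr),\qquad\mathrm{Lang}(g)=g^{-1}\theta(g).$$
The group $\mathbf P\cap J$ acts on it through $L^\theta$. Write $\langle v\rangle$ for the shift and twist $[2\ell(v)](\ell(v))$.

**Proposition 3.4.** *The following identifications are compatible with $\mathrm{Fr}$.*

1. *$\mathsf T(\nabla_v,C)\cong\Psi_v(C)^{H\cap J}\langle v\rangle$.*
2. *$\mathsf T(A*\nabla_v,C)\cong(\Phi(A)\otimes\Psi_v(C))^{\mathbf P\cap J}\langle v\rangle$, naturally in $A$. For the skyscraper sheaf, this is (1) by Frobenius reciprocity.*

*Moreover, let $v=xy$ and $v'=y\delta(x)$ come from an arrow $p\to p'$. Under (1), the cyclicity isomorphism $\mathsf T(\nabla_v,C)\cong\mathsf T(\nabla_{v'},C)$ is translation by $\dot x^{-1}$, up to a nonzero scalar independent of $C$.*

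*Proof.* (1) Apply Lemma 3.2 to (3.1), with $\Sigma=H\dot vH$ and base point $\dot v$. The action is transitive by Lemma 1.2. A stabilizer $S_a$ has finite image in $T$, so its identity component is pro-unipotent.

The base is homogeneous and $\nabla_v$ is constant on it. Hence the $*$-restriction of the sheaf to the fiber is canonically the tensor product of $\lambda^!\tilde C$ with the stalk of $\nabla_v$. This stalk is $\Lambda\langle v\rangle$.

(2) Take $\Sigma=\mathbf P\dot vB$, and choose $Y$ and the congruence quotient to be $\mathbf P$-stable. Inducing from $H$ to $\mathbf P$ rewrites (3.1) as $\mathbf P$-equivariant cohomology of $\mathbf P/H\times\bar\Sigma\times Y$. Lemma 3.2 applies, since the stabilizers have finite image in $L$. The fiber is $\mathbf P/H\times Y$.

By $(*)$, we have $\Sigma=\mathbf P\times^HH\dot vH$. Also $g^{-1}\dot v\sigma(g)=\mathrm{Lang}(g)\dot v$ for $g\in L$. The sheaf on the fiber is therefore $(\mathrm{Lang}^*A\boxtimes\lambda^!\tilde C)\langle v\rangle$, and (2) follows from the Künneth formula.

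For the last assertion, apply the first formula of Lemma 3.1 to the double bar complex. It becomes the $H\times H$-equivariant cohomology of the space of tuples $(h_1,h_2,y_1,y_2)$ with
$$h_1\in H\dot xH,\qquad h_2\in H\dot yH,\qquad y_1=h_1y_2.$$
We truncate this space as before. The coefficient sheaf is $\nabla_x(h_1)\otimes^!\nabla_y(h_2)\otimes^!\tilde C(h_2\sigma y_1,y_2)$.

The two contractions of the double bar complex are composition of kernels in the two possible orders, as one checks on external products. They are thus the direct images along
$$(h_1,h_2,y_1,y_2)\mapsto(h_1h_2,y_1)\quad\text{and}\quad(h_1,h_2,y_1,y_2)\mapsto(h_2\sigma(h_1),y_2).$$

The product $xy$ is reduced. So by Lemma 1.2, $H\times H$ acts transitively on the pairs $(h_1,h_2)$. The stabilizer of $(\dot x,\dot y)$ is $\{(k,\dot x^{-1}k\dot x);\ k\in H\cap J\}$. Apply Lemma 3.2 at this point, which the two maps send to $\dot v$ and $\dot v'$. On the fiber, the two descriptions differ by $y_2=\dot x^{-1}y_1$. The only other difference is an identification of the stalks of $\nabla_v$ and $\nabla_{v'}$. These are lines independent of $C$. ∎

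*Remark.* For $K=\emptyset$, the space $\Phi(\mathbb 1)$ is one-dimensional. By (2), every automorphism of $\mathbb 1*\nabla_v$ acts on $\mathsf T(\nabla_v,C)$ by a scalar independent of $C$.

## 4. Two realizations of the same complex

**4.1.** We recall two theorems of Bezrukavnikov and Yun.

**(E)** [BY, §3]. Let $H=B$. There is a monoidal functor $\iota$ from $\mathcal S$ to $\mathcal C$ sending $B_s$ to the dualizing complex of $\overline{BsB}/B$. It identifies morphisms of degree $m$ with $\mathrm{Ext}^m$, on which $\mathrm{Fr}^*$ acts by $q^{m/2}$. Its image generates $\mathcal C$. Up to scalars, $\iota(\eta)$ and $\iota(\varepsilon)$ are the adjunction maps. In particular, the cone of $\iota(\eta)$ is $\nabla_s$.

**(M)** [BY, §4 and Appendices A, C]. Let $H=U$. There is a monoidal functor $\iota$ from $\mathcal S$, with the grading forgotten, to ind-monodromic complexes. It satisfies $\iota(R)=\mathbb 1$ and
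$$R\mathrm{Hom}(\iota P,\iota P')=\hat R\otimes_R\mathrm{Hom}(P,P'),$$
concentrated in degree $0$. Here $\hat R$ is the completion at the ideal $R_+$ of positive degree elements. The ring $R$ acts by the logarithm of monodromy, and $\mathrm{Fr}^*$ acts on linear forms by $q^{-1}$.

The objects $\iota P$ are tilting. They are finite extensions of the $\mathbb 1*\nabla_x[-\ell(x)]$, and generate the same triangulated category as these objects. The cone of $\iota(\eta)$ is $\mathbb 1*\nabla_s[-1]$. The fiber of $\iota(\varepsilon)$ is the $!$-extension of the same shifted local system.

In [BY], statement (M) is formulated for pro-objects and for $\mathrm{Sym}(X_*(T)\otimes\Lambda)$. We have applied Verdier duality and the self-duality of $\mathcal S$. We have also identified $X_*(T)\otimes\Lambda$ with $X^*(T)\otimes\Lambda$ by a form invariant under $W$ and $\delta$.

The functors $\iota$ are inverse to equivariant cohomology and to the Whittaker functor $\mathbb V$ of [BY]. These are built from the pinned group over $\mathbb F_q$, so they commute with $\mathrm{Fr}$ and $\delta$. Since we use $\sigma_+$ in (E) and $\sigma_-$ in (M), **the functor $\sigma_*$ corresponds to $\varphi$ in both cases.**

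In the next two propositions, $C=F_{w^{-1}}$. The complex $A$ is either $F_{v_p}$, or $B_sF_{v_p}$ with $s\in K$ as in $(*)$. We extend $\iota$ to these complexes by convolving cones. "Compatible" means compatible with the maps induced by $\eta$ and $\varepsilon$, and with the isomorphisms of §2.3.

**4.2.** We begin with the equivariant case.

**Proposition 4.1.** *Let $H=B$. Frobenius acts semisimply on the cohomology of $\mathsf T(\iota A,\iota C)$. Its $q^{m/2}$-eigenspace in degree $m-n$ is $\mathbf H_{n,m}(A,C)$, and these eigenspaces exhaust the cohomology. The identifications are compatible.*

*Proof.* The complexes $\iota A$ and $\iota C$ have finite Frobenius-equivariant filtrations, with graded pieces $\iota(A_n)[n]$ and $\iota(C_n)[n]$. By (E), we may compute $\mathsf T$ using only objects in the image of $\mathcal S$.

Filter the bar complex by the sum of the bar degree and these two filtration degrees. By (E), the first page of the spectral sequence, with its differential, is the complex defining $\mathbf H(A,C)$. Frobenius acts on internal degree $m$ by $q^{m/2}$. Every higher differential changes $m$, and so vanishes. The filtration is exhaustive and bounded below. In a fixed cohomological degree, its graded pieces have distinct eigenvalues. This proves the first assertions.

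The identification is natural for Frobenius-invariant filtered morphisms, in particular for $\eta$ and $\varepsilon$. It respects cyclicity, because both contractions of the double bar complex are filtered and induce the algebraic contractions on the first page.

It remains to lift the homotopy equivalences of §2.3. Consider the complex of filtered morphisms between two filtered objects of the above kind. The same weight argument shows that its higher differentials vanish. So every chain map of internal degree zero lifts to a Frobenius-invariant filtered morphism.

A lift of a homotopy equivalence is an isomorphism. Indeed, the first page computing morphisms from any $\iota P$ into its cone is acyclic. ∎

**4.3.** In the monodromic case, the functor $\iota$ extends to an exact functor on $K^b(\mathcal S)$. It is compatible with convolution, $\sigma_*$ and $\mathrm{Fr}^*$. This holds because the full dg subcategory on the tilting objects has cohomology only in degree $0$, and so is an ordinary additive category. The grading gives the objects $\iota A$ Weil structures.

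**Proposition 4.2.** *Let $H=U$. Then*
$$H^{-n}\mathsf T(\iota A,\iota C)=\bigoplus_m\mathbf H_{n,m}(A,C),$$
*and Frobenius acts on the $m$-th summand by $q^{-m/2}$. The identifications are compatible.*

*Proof.* Let $\mathrm{Kos}$ be the Koszul resolution of $R/R_+$. Let $\mathcal D_0\subset K^b(\mathcal S)$ be the thick subcategory generated by the $\mathrm{Kos}\otimes_RP$. It consists of the complexes on which $R_+$ acts nilpotently from the left.

Soergel bimodules are supported on finite unions of graphs of elements of $W$. So nilpotence from the left is equivalent to nilpotence from the right, and $\mathcal D_0$ is a two-sided ideal.

By (M), the objects $\iota(\mathrm{Kos}\otimes_RP)$ are finite extensions of $*$-extensions of shifted constant sheaves, and they generate $\mathcal C$. Completion does not change morphisms out of $\mathrm{Kos}\otimes_RP$. Thus $\iota$ identifies $\mathcal D_0$ with $\mathcal C$, up to idempotent completion.

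Let $N(P,P')=\mathrm{Hom}(P,A\varphi(P')C)$. We obtain a map
$$\mathsf T(\iota A,\iota C)=HH(\mathcal D_0;N)\longrightarrow HH(K^b(\mathcal S);N),\tag{a}$$
which is compatible and Frobenius-equivariant. We show that it is an isomorphism.

The right adjoint projection onto the ind-completion of $\mathcal D_0$ is local cohomology $R\Gamma_{R_+}$. By Yoneda's lemma, the source of (a) is $R\Gamma_{R_+}$ of its target, where $R$ acts by left multiplication on $P'$. So it suffices to prove that $\mathbf H(A,C)$ is $R_+$-torsion.

Let $f\in R^{W_K}$ be homogeneous of positive degree, taking $K=\emptyset$ if $A=F_v$. The ring $R^{W_K}$ is stable under $v\varphi$ and commutes with $B_s$. By §2.1, the action of $f$ on $P'$ is homotopic to the action of $v\varphi(f)$ on $P$. On Hochschild homology, the actions through $P$ and $P'$ agree. Hence $f-v\varphi(f)$ acts by zero.

A power of $v\delta$ is a translation, so its eigenvalues on linear forms are roots of unity. Therefore $1-v\varphi$ is invertible in each positive degree. It follows that $R_+^{W_K}$ acts by zero. The ideal it generates has radical $R_+$, which proves that (a) is an isomorphism. ∎

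## 5. The duality

**5.1.** Suppose that $K$ satisfies $(*)$, and let $s\in K$. The group $L^\theta$ has relative semisimple rank one. So $\Phi(\mathbb 1)=1\oplus\mathrm{St}$, in degree $0$.

**Lemma 5.1.** *On cohomology, the kernel of $\Phi(\iota\eta)$ and the image of $\Phi(\iota\varepsilon)$ are as follows.*

| | kernel of $\eta$ | image of $\varepsilon$ |
|---|---|---|
| $H=B$ | $\mathrm{St}$ | $1$ |
| $H=U$ | $1$ | $\mathrm{St}$ |

*Proof.* Let $X_s$ be the Deligne–Lusztig curve of $L$ attached to $s$. It is smooth and affine, and it is connected because $K$ is a single orbit. In its Euler characteristic, $1$ and $\mathrm{St}$ have multiplicities $1$ and $-1$ [DL]. So $1$ occurs only in $H^0$ and $H^2_c$, and $\mathrm{St}$ only in $H^1$ and $H^1_c$, each time once.

Put $Z=\Phi(\iota B_s)$. For $H=B$, we have triangles
$$\Phi(\mathbb 1)\to Z\to R\Gamma(X_s)[2],\qquad R\Gamma_c(X_s)[2]\to Z\to\Phi(\mathbb 1)[2].$$
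The Steinberg part of $Z$ lies in degrees $\{0,-1\}$ by the first triangle, and in degrees $\{-1,-2\}$ by the second. So both maps vanish on Steinberg parts. On trivial parts the connecting maps vanish for degree reasons. There, $\eta$ is injective and $\varepsilon$ is surjective.

For $H=U$, integrate along $T$ as in Lemma 3.3. On monodromic sheaves this commutes with both kinds of extension. We get triangles
$$\Phi(\mathbb 1)\to Z\to R\Gamma(X_s)[1],\qquad R\Gamma_c(X_s)[1]\to Z\to\Phi(\mathbb 1).$$
All Steinberg parts lie in degree $0$, so on them $\eta$ is injective and $\varepsilon$ is surjective.

The trivial part of $Z$ lies in degrees $\{0,-1\}$ and in degrees $\{0,1\}$, hence in degree $0$. Both connecting maps are therefore isomorphisms on trivial parts. So $\eta$ and $\varepsilon$ vanish there. ∎

**Lemma 5.2.** *For $H=U$, there is an isomorphism of Weil sheaves*
$$\iota F_x\cong\mathbb 1*\nabla_x[-\ell(x)](-\ell(x)).$$

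*Proof.* We may assume that $x=s$. Two Weil structures on $\mathbb 1*\nabla_s$ differ by a unit of $\hat R$. Since $\mathrm{Fr}-1$ is invertible on $R_+\hat R$, we may change the isomorphism to make this unit a constant.

The constant does not depend on $\sigma$. Compute it with $\delta=1$, $v=1$ and $K=\{s\}$. By the proof of Lemma 5.1, the connecting map embeds $H^{-1}\Phi(\iota F_s)$, Frobenius-equivariantly, as the constant functions in $\Phi(\mathbb 1)$. With the Weil structure of $\mathbb 1*\nabla_s[-1]$, this line would be $H^0(X_s)(1)$. The required twist is thus $(-1)$. ∎

**5.2. Proof of Theorem A.** Put $\mathbf H=\mathbf H(F_v,F_{w^{-1}})$. For $H=B$, Lemma 3.3 and Proposition 3.4 give
$$\mathsf T(\iota F_v,\iota F_{w^{-1}})=M^+\langle v\rangle,$$
with $M^+_{i,*}$ placed in degree $-i$ before the shift. So $M^+_{i,j}$ appears in degree $-i-2\ell(v)$ and weight $-j-2\ell(v)$. Proposition 4.1 yields
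$$M^+_{i,j}\cong\mathbf H_{i-j,\,-j-2\ell(v)}.\tag{5.1}$$
This is Theorem A. ∎

**5.3. Proof of Theorem B.** For $H=U$, the same results together with Lemma 5.2 give
$$\mathsf T(\iota F_v,\iota F_{w^{-1}})=M^-[-d](-\ell(w)).$$
So $M^-_{i',j'}$ appears in degree $d-i'$ and weight $2\ell(w)-j'$. Proposition 4.2 yields
$$M^-_{i',j'}\cong\mathbf H_{i'-d,\ j'-2\ell(w)}.\tag{5.2}$$
Comparing (5.1) and (5.2), we obtain
$$D:M^+_{i,j}\xrightarrow{\sim}M^-_{i+d-j,\,2d-j}.$$

We now determine how $D$ interacts with the Hecke algebra. Let $p$ be generic, and choose a chain from $p^0$ to $p$ by Lemma 1.1. Composing the maps of §2.3 and their inverses gives
$$c:\mathbf H\xrightarrow{\sim}\mathbf H(F_{v_p},F_{w^{-1}}).$$
By Propositions 3.4, 4.1 and 4.2, and the remark after Proposition 3.4, the map $c$ has the same description in both realizations. It is translation by the inverse of a lift of $z_p$, multiplied by a nonzero scalar $a^\pm$ independent of $w$.

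First let $\omega\in\Omega_b\cap W$, and take $p=\omega p^0$. Then $z_p=\omega$ and $v_p=v$. So $c$ acts on $M^\pm$ as $a^\pm T_\omega^{-1}$. Since $D$ commutes with $c$,
$$DT_\omega=\chi(\omega)T_\omega D,\qquad\chi(\omega)=a^+/a^-.$$
For $w=v$ the modules are nonzero, so $\chi$ is a character of $\Omega_b\cap W$.

Next let $O$ be an orbit of walls as in §1.2. Take $p$ close to $p_O$, and $s\in K$. Proposition 3.4(2) identifies the decomposition $\Phi(\mathbb 1)=1\oplus\mathrm{St}$ with
$$M^\pm=e_OM^\pm\oplus(1-e_O)M^\pm.$$
Transport by $c^{-1}$ the kernel of $\eta$ and the image of $\varepsilon$ in $\mathbf H(F_{v_p},F_{w^{-1}})$. This gives two subspaces of $\mathbf H$, defined without reference to a realization.

By Lemma 5.1, the first subspace is $(1-e_O)M^+$ under (5.1) and $e_OM^-$ under (5.2). The second is $e_OM^+$ under (5.1) and $(1-e_O)M^-$ under (5.2). Hence $De_O=(1-e_O)D$, that is,
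$$DT_O=(q_O-1-T_O)D=-q_OT_O^{-1}D.$$

Finally, extend $\chi$ to the abelian group $\Omega_b$. The formulas $T_O\mapsto-q_OT_O^{-1}$ and $T_\omega\mapsto\chi(\omega)T_\omega$ define an automorphism of $\mathcal H_b$ that preserves $\mathcal H_b^\circ$. Inducing $D$ by (1.1) proves Theorem B. ∎

**5.4. Proof of Theorem C.** Suppose that $X_{\tilde w}(b)$ is nonempty of dimension $r$. Its groups $H_{i,j}$ vanish unless $j\le i\le2r$. The group $H_{2r,2r}$ has the $r$-dimensional components as a basis. It has nonzero $I_b$-invariants, since $I_b$ acts on the components with finite orbits.

So the largest $j$ with $M_{*,j}(\tilde w,b)\ne0$ is $2r$, and it occurs only for $i=2r$. Theorem A now gives the nonemptiness criterion and (1). Applying $(i,j)\mapsto(i+d-j,2d-j)$ gives (2).

For (3), the only straight element in the class of $b$ has length zero, and the kernel of $J_b\to\pi_1(G)$ is $I_b$. Deligne–Lusztig reduction shows that $X^\circ_{\tilde w}(b)$ is of finite type. By §1.3, $I_b$ acts trivially on its homology. The same holds for $\tilde w^{-1}$ and $b^{-1}$. So $M^\pm$ is the full homology of $X^\pm$, and (3) follows from (5.1) and (5.2). ∎
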